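\documentclass{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newtheorem{ThmI}{Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\newcommand{\DM}{\mathrm{DM}^{\mathrm{gm}}}
\newcommand{\DMe}{\mathrm{DM}^{\mathrm{eff}}}
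\newcommand{\DMab}{\mathrm{DM}^{\mathrm{eff}}_{\mathrm{ab}}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\Nume}{\mathrm{Num}^{\mathrm{eff}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Kb}{\mathrm{K}^{\mathrm b}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\overline{\FF}_p}

\begin{document}
\title{Tannakian categories without duals and effective motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Deligne's theorem on the existence of super fiber functors to tensor categories whose objects need not have duals. In the triangulated setting, under the sole finiteness assumption that each object is killed by a Schur functor, every prime tensor ideal is the kernel of a fiber functor, and these functors detect tensor nilpotence. We deduce the tensor triangular spectrum for representations of any affine monoid scheme in characteristic zero. We then determine the primes of effective motives: unconditionally for Nori motives and for abelian varieties over $\Fp$, and for all Voevodsky motives if the non-effective category is simple.
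\end{abstract}
\maketitle

\section{Introduction}

Fix a perfect field $\FF$. Geometric motives over $\FF$ are built in two steps. Varieties generate a triangulated category of effective motives, and then the Tate motive is inverted. By Voevodsky's cancellation theorem \cite{Voe10}, the result is a fully faithful tensor functor
\begin{equation}\label{eq:incl}
\DMe(\FF;\QQ)\hookrightarrow\DM(\FF;\QQ).
\end{equation}
Gallauer \cite{Gal} proved that if the target is the derived category of a Tannakian category, then it is \emph{simple}: it has no proper thick tensor ideal other than $0$. Nothing of the kind holds for the source. The motives divisible by $\QQ(1)$ form a proper ideal, and both the generalized Hodge conjecture and Bloch's conjecture on zero-cycles are predictions about which motives belong to it. It is thus in the effective category that rational motives should have an interesting spectrum of prime ideals in the sense of Balmer \cite{Bal05}.

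The difficulty is that effective motives have no duals, while the usual tools, such as Tannaka duality and homological residue fields, rely on them. We show that in characteristic zero one can do without. By a \emph{fiber functor} on a tensor triangulated category we mean a homological, symmetric monoidal functor to finite dimensional super vector spaces over some field. On $\DMe(\FF;\QQ)$, this is a homology theory with a K\"unneth formula, but possibly without Poincar\'e duality. Our main result on motives is the following (see Proposition~\ref{prop:motives} and Theorem~\ref{thm:motives}).

\begin{ThmI}\label{A}
\leavevmode
\begin{enumerate}
\item Every prime of $\DMe(\FF;\QQ)$ which contains the kernel of the $\ell$-adic realization is the kernel of a fiber functor.
\item The category $\DM(\FF;\QQ)$ is simple if and only if the passage to numerical motives induces a homeomorphism
\[
\Spc(\Kb(\Nume(\FF)))\xrightarrow{\ \sim\ }\Spc(\DMe(\FF;\QQ)).
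\]
\end{enumerate}
\end{ThmI}

This rests on a statement which has nothing to do with motives. We call \emph{$2$-ring} an idempotent complete tensor triangulated category given with an $\infty$-categorical enhancement. It is \emph{Schur-finite} if it is $\QQ$-linear and every object is killed by some Schur functor. No object is assumed to be dualizable. We prove the following in Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\begin{ThmI}\label{B}
In a Schur-finite $2$-ring, the prime ideals are exactly the kernels of fiber functors. Two fiber functors with the same kernel annihilate the same morphisms. A morphism is $\otimes$-nilpotent if and only if all fiber functors annihilate it.
\end{ThmI}

For rigid abelian categories, the existence of super fiber functors is the theorem of Deligne \cite{Del}. It was extended to rigid additive categories by O'Sullivan \cite{OS}, and to rigid $2$-rings by Hyslop \cite{Hys}, building on \cite{BHR}. Theorem~\ref{B} removes rigidity from Hyslop's theorem, and its proof does not use the latter. We follow Deligne's plan of splitting copies of the unit off an object $X$ until a Schur identity stops the process. Deligne achieves each splitting with an algebra constructed from $X$ and its dual. The new point is that the dual can be replaced by a passage to the opposite category. Results in a similar spirit are known for prime varieties of algebras \cite{Raz} and for twisted commutative algebras \cite{Sno}.

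Theorem~\ref{B} implies a version of Deligne's theorem for abelian categories without duals (Theorem~\ref{thm:abelian}). It also gives the following (see Theorem~\ref{thm:monoid}).

\begin{ThmI}\label{C}
Let $M$ be an affine monoid scheme over a field of characteristic zero. The primes of $\Db(\rep M)$ are the ideals
\[
\cP_e=\{X\mid e\text{ acts as zero on the cohomology of }X\},
\]
where $e$ runs through the idempotents of $M$ over extension fields.
\end{ThmI}

A group has one idempotent, and in that case we recover the simplicity theorem of \cite{Gal}, credited there to Rydh. For left regular bands the spectrum is computed in \cite{Xu}. Theorem~\ref{C} applies in particular to Nori's effective motives.

Finally, we make the spectrum explicit. Let $Y$ be the profinite set of $p$-adic places of the maximal CM extension $\QQ^{\mathrm{cm}}$ of $\QQ$, and let $\iota$ denote complex conjugation. The next result (Theorem~\ref{thm:finite}) uses the Tate conjecture for abelian varieties over finite fields, which follows from the preprint \cite{OAI} and \cite{Mil99}.

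\begin{ThmI}\label{D}
The primes of the category of effective motives generated by abelian varieties over $\Fp$ correspond to the Galois orbits of closed subsets $Z\subset Y$ with $Z\cap\iota Z=\emptyset$, together with one generic point.
\end{ThmI}

This space has infinite Krull dimension, and it collapses to a point once $\QQ(1)$ is inverted. Theorem~\ref{thm:hodge} gives a conditional counterpart over $\CC$, with Hodge gradings in the role of places.

We stress that we do not prove that $\DM(\FF;\QQ)$ is simple, nor that it is Schur-finite. These conjectures remain open, and they appear as explicit assumptions wherever they are used. Note also that without duals, the spectrum classifies the \emph{radical} thick tensor ideals \cite[Theorem~4.10]{Bal05}, and that there are others, such as $\DMe(\FF;\QQ)(2)$.

\section{Fiber functors in the absence of duals}

A \emph{$2$-ring} is an essentially small, idempotent complete, stable symmetric monoidal $\infty$-category whose tensor product is exact in each variable. Functors of $2$-rings are exact and symmetric monoidal. All our $2$-rings are $\QQ$-linear, and $\Hom$ refers to the homotopy category. For a morphism $f$ and an object $X$ we write $f\otimes X$ for $f\otimes\id_X$. We put $\unit^{p|q}=\unit^{\oplus p}\oplus\unit[1]^{\oplus q}$, and denote by $S_\lambda$ the Schur functor attached to a partition $\lambda$.

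\begin{Rem}[Schur functors]\label{rem:schur}
We will use the following facts, none of which involves duals.
\begin{enumerate}
\item If $\mu\subset\lambda$ then $S_\lambda X$ is a summand of $S_\mu X\otimes X^{\otimes(|\lambda|-|\mu|)}$ \cite[\S\,1]{Del}.
\item In a non-zero $2$-ring, $S_\lambda(\unit^{p|q})=0$ if and only if $\lambda$ contains the rectangle with $p+1$ rows and $q+1$ columns. The same holds for a super vector space of dimension $(p|q)$ \cite[Corollaire~1.9]{Del}. In particular, the Schur functors which kill a super vector space determine its dimension.
\item Given a cofiber sequence $X'\to X\to X''$, the object $S_\lambda X$ has a finite filtration with associated graded $S_\lambda(X'\oplus X'')$. For $\Lambda^nX$, the graded pieces are the $\Lambda^iX'\otimes\Lambda^{n-i}X''$. Indeed, the associated graded functor on filtered objects is symmetric monoidal; see also \cite[\S\,3]{Hys}. Together with \cite[Corollaire~1.13]{Del}, this shows that the Schur-finite objects form a thick subcategory closed under tensor products.
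\end{enumerate}
\end{Rem}

\begin{Def}
A \emph{fiber functor} on a $2$-ring $\cK$ is an additive symmetric monoidal functor $\omega$ from the homotopy category of $\cK$ to finite dimensional super vector spaces over a field, which sends distinguished triangles to exact sequences. Its \emph{kernel} is the prime ideal of objects $X$ with $\omega(X)=0$. A set $S$ of morphisms is \emph{multiplicative} if it contains $\id_\unit$, is closed under $\otimes$, and contains no zero morphism.
\end{Def}

This section is devoted to the following result.

\begin{Thm}\label{thm:main}
Let $\cK$ be a Schur-finite $2$-ring, and let $S$ be a multiplicative set of morphisms in $\cK$. There is a fiber functor $\omega$ with $\omega(f)\neq0$ for all $f\in S$. It can be chosen to come from a functor of $2$-rings $\cK\to\Perf(R)$, where $\pi_*R=L[\beta^{\pm1}]$ for a field $L$ and a class $\beta$ of degree $2$.
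\end{Thm}

We say that a functor of $2$-rings is \emph{dominant} if its image generates the target as a thick subcategory. By Remark~\ref{rem:schur}(c), the target of such a functor is Schur-finite if the source is. The first lemma is our substitute for duals.

\begin{Lem}\label{lem:split}
Let $X$ be an object of a $2$-ring $\cK$. There is a dominant functor $F:\cK\to\cK'$ such that $\unit$ is a direct summand of $F(X)$, and such that for every morphism $f$ in $\cK$,
\[
F(f)=0\quad\Longleftrightarrow\quad f\otimes\Sym^nX=0\text{ for some }n\geq0.
\]
\end{Lem}

\begin{proof}
Given a commutative algebra $A$ in $\Ind(\cK)$, write $\cK_A$ for the thick subcategory of $A$-modules generated by the $U\otimes A$ with $U\in\cK$. It is a $2$-ring, and $\cK\to\cK_A$ is dominant. We suppress this functor from the notation, so that $\Hom_{\cK_A}(U,V)=\Hom(U,V\otimes A)$ for $U,V\in\cK$.

First take $A=\bigoplus_b\Sym^bX$, the free commutative algebra on $X$, and put $\cK_1=\cK_A$. Multiplication $X\otimes A\to A$ is a morphism $\varphi:X\to\unit$ in $\cK_1$, and $\Sym^b\varphi:\Sym^bX\to\unit$ is multiplication by the summand $\Sym^bX$ of $A$. Objects of $\cK$ are compact in $\Ind(\cK)$. For $U,V\in\cK$ we therefore have a bijection
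\begin{equation}\label{eq:phi}
\bigoplus_{b\geq0}\Hom_\cK(U,V\otimes\Sym^bX)\xrightarrow{\sim}\Hom_{\cK_1}(U,V),\qquad g\mapsto(V\otimes\Sym^b\varphi)\circ g.
\end{equation}

The opposite category $\cK_1^{\mathrm{op}}$ is again a $2$-ring. It has the same symmetric powers as $\cK_1$, since these are the images of the symmetrizing idempotents. Apply the construction just given to $\cK_1^{\mathrm{op}}$ and $X$, and take the opposite of the result. We obtain a dominant functor $\cK_1\to\cK_2$ and a morphism $v:\unit\to X$ in $\cK_2$ for which the dual of \eqref{eq:phi} holds. Combining the two bijections, we find for $U,V\in\cK$:
\begin{equation}\label{eq:both}
\begin{split}
\bigoplus_{a,b\geq0}\Hom_\cK(U\otimes\Sym^aX,V\otimes\Sym^bX)&\xrightarrow{\sim}\Hom_{\cK_2}(U,V),\\
g&\mapsto(V\otimes\Sym^b\varphi)\circ g\circ(U\otimes\Sym^av).
\end{split}
\end{equation}

Let $t=\varphi\circ v\in\End_{\cK_2}(\unit)$. For $f:U\to V$ in $\cK$, the bijection \eqref{eq:both} sends $f\otimes\Sym^nX$ to $f\otimes\Sym^n(t)=t^nf$. Now let $\cK'=(\cK_2)_{\unit[t^{-1}]}$. The morphism groups between objects of $\cK_2$ are localized at $t$ in $\cK'$. Hence $f$ vanishes in $\cK'$ if and only if $t^nf=0$ in $\cK_2$ for some $n$, that is, if and only if $f\otimes\Sym^nX=0$ in $\cK$ for some $n$. As $t$ is invertible in $\cK'$, the morphism $v$ is split injective there.
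\end{proof}

The second lemma handles objects from which nothing can be split off.

\begin{Lem}\label{lem:kill}
Let $S$ be a multiplicative set in a $2$-ring $\cK$. Suppose that $f\otimes\Sym^mX=0$ and $g\otimes\Lambda^nX=0$ for some $f,g\in S$. Then there is a dominant functor $\cK\to\cK'$ which annihilates $X$ but no element of $S$.
\end{Lem}

\begin{proof}
Let $\cJ$ consist of the objects $Z$ with $s\otimes Z=0$ for some $s\in S$. It is closed under summands, shifts, and tensoring with any object. Let $Z'\to Z\to Z''$ be a cofiber sequence with $s'\otimes Z'=0$ and $s''\otimes Z''=0$. Then $s''\otimes Z$ factors through a morphism of the form $V\otimes Z'\to V\otimes Z$, and it follows that $s'\otimes s''\otimes Z=0$. So $\cJ$ is a thick tensor ideal. Its radical $\sqrt\cJ$, the class of objects with a tensor power in $\cJ$, is then one too \cite[Lemma~4.2]{Bal05}. We let $\cK'$ be the idempotent completion of $\cK/\sqrt\cJ$.

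Note that $m,n\geq1$. A partition of $mn$ has a row of length at least $m$ or a column of length at least $n$. By Remark~\ref{rem:schur}(a), $f\otimes g\otimes X^{\otimes mn}=0$, so $X$ vanishes in $\cK'$. If $s\in S$ vanished in $\cK'$, it would factor through an object $Z$ with $s'\otimes Z^{\otimes r}=0$ for some $s'\in S$ and $r\geq1$. Then $s'\otimes s^{\otimes r}=0$, which is impossible.
\end{proof}

The third lemma identifies the end of the process.

\begin{Lem}\label{lem:field}
Let $\cL$ be a non-zero $2$-ring in which every object is isomorphic to some $\unit^{p|q}$. Then the endomorphism ring spectrum $R$ of the unit satisfies $\pi_*R=L[\beta^{\pm1}]$, with $L$ a field and $\beta$ of degree $2$.
\end{Lem}

\begin{proof}
A tensor product of non-zero objects of $\cL$ is non-zero. The object $\unit[2]$ is non-zero and killed by $\Lambda^2$, so $\unit[2]\simeq\unit$ by Remark~\ref{rem:schur}(b). This provides $\beta$.

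We next show that any $\theta:\unit[-1]\to\unit$ is zero. Form the distinguished triangle
\[
\unit[-1]\xrightarrow{\theta}\unit\xrightarrow{i}E\to\unit.
\]
By Remark~\ref{rem:schur}(c) we have $\Lambda^3E=0$ and $\Lambda^2E\simeq\unit$. Thus $E\simeq\unit^{2|0}$, and $i$ is given by two elements $x,y\in\pi_0R$. In characteristic zero, $B=\QQ[x,y]$ is the free $E_\infty$-algebra on two generators of degree $0$. So there is a functor of $2$-rings $\Perf(B)\to\cL$ which sends $(x,y):B\to B^2$ to $i$. The second exterior power of the complex $B\to B^2$, placed in homological degrees $1$ and $0$, is the Koszul complex of $x,y$. Consequently
\[
\cone(x)\otimes\cone(y)\simeq\Lambda^2\cone(i)\simeq\Lambda^2\unit=0.
\]
One of $x,y$ is therefore invertible. Hence $i$ is split injective, and $\theta=0$.

We now know that $\pi_*R$ is even. For $a\in\pi_0R$, it follows that $\pi_0R/(a)\simeq\Hom(\unit,\cone(a))$ is a free $\pi_0R$-module. So $a$ is either zero or a unit.
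\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a functor out of $\cK$ \emph{admissible} if it is dominant and annihilates no element of $S$. Its target is then non-zero and Schur-finite, and the image of $S$ is multiplicative. Admissible functors are stable under composition. They are also stable under transfinite composition, because every object in a filtered colimit of $2$-rings comes from some stage, and a morphism which vanishes in the colimit vanishes at some stage.

We claim that any $X\in\cK$ becomes isomorphic to some $\unit^{p|q}$ under an admissible functor. Choose $\lambda$ with $S_\lambda X=0$. Suppose that after an admissible functor we have reached a decomposition $X\simeq\unit^{p|q}\oplus X'$; at the start, $p=q=0$. At least one of the following applies.
\begin{itemize}
\item We have $f\otimes\Sym^nX'\neq0$ for all $f\in S$ and all $n$. The functor of Lemma~\ref{lem:split} for $X'$ is then admissible, and allows us to increase $p$ by one.
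\item We have $f\otimes\Lambda^nX'\neq0$ for all $f\in S$ and all $n$. Since $\Sym^n(X'[-1])\simeq(\Lambda^nX')[-n]$, the same lemma for $X'[-1]$ allows us to increase $q$ by one.
\item Lemma~\ref{lem:kill} applies to $X'$, and the claim is proved.
\end{itemize}
At each stage $S_\lambda(\unit^{p|q})$ is a summand of $S_\lambda X=0$, so $p+q<|\lambda|$ by Remark~\ref{rem:schur}(b). The third case must therefore occur after finitely many steps.

Well-order the isomorphism classes of objects of $\cK$ and apply the claim to each in turn. This yields an admissible functor $\cK\to\cK^{(1)}$ under which all objects become of the form $\unit^{p|q}$. Repeat this with $\cK^{(1)}$ and so on, and let $\cL$ be the colimit of the $\cK^{(n)}$. The functor $\cK\to\cL$ is admissible, and Lemma~\ref{lem:field} applies to $\cL$. As $\cL$ is generated by its unit, it is $\Perf(R)$. Homotopy groups identify its homotopy category with finitely generated graded $L[\beta^{\pm1}]$-modules, that is, with finite dimensional super vector spaces over $L$. This identification is homological and symmetric monoidal.
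\end{proof}

\begin{Cor}\label{cor:main}
Let $\cK$ be a $2$-ring and $\cP$ a prime ideal.
\begin{enumerate}
\item $\cP$ is the kernel of a fiber functor if and only if each $X\in\cK$ satisfies $S_\lambda X\in\cP$ for some $\lambda$.
\item If $\omega$ has kernel $\cP$, the dimensions of the spaces $\omega(X)$ and the ranks of the maps $\omega(f)$ depend only on $\cP$.
\item In that case, $\omega(f)=0$ if and only if $f^{\otimes n}\otimes Z=0$ in $\cK/\cP$ for some $n\geq1$ and some $Z\notin\cP$.
\item If $\cK$ is Schur-finite, a morphism is $\otimes$-nilpotent if and only if every fiber functor annihilates it.
\end{enumerate}
\end{Cor}

\begin{proof}
The condition in (a) is necessary by Remark~\ref{rem:schur}(b). If it holds, we apply Theorem~\ref{thm:main} to the idempotent completion of $\cK/\cP$ and the set of all $\id_Z$ with $Z\notin\cP$.

For (b), the dimension of $\omega(X)$ is determined by the set of $\lambda$ with $S_\lambda X\in\cP$. For $f:X\to X'$, the long exact sequence gives, in terms of total dimensions,
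\[
2\operatorname{rank}\omega(f)=\dim\omega(X)+\dim\omega(X')-\dim\omega(\cone f).
\]

The condition in (c) is clearly sufficient. If it fails, the morphisms $f^{\otimes n}\otimes Z$ with $n\geq0$ and $Z\notin\cP$ form a multiplicative set in $\cK/\cP$. Theorem~\ref{thm:main} provides a fiber functor with kernel $\cP$ which does not annihilate $f$, and so $\omega(f)\neq0$ by (b).

For (d), apply Theorem~\ref{thm:main} to the set of tensor powers of a morphism which is not $\otimes$-nilpotent.
\end{proof}

\begin{Rem}[Comparison with the rigid case]
For rigid $\cK$, parts (b) and (c) express that $\cP$ lies under a unique homological prime in the sense of \cite{Bal20}. This can fail without Schur-finiteness \cite{BHR}. A non-rigid example is the derived category of polynomial functors. Its non-zero primes are indexed by super dimensions \cite[Appendix~A]{Hys}, while its zero ideal is a prime which does not satisfy the condition in (a).
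\end{Rem}

\section{Primes of (derived) effective Tannakian categories}

In this section, an \emph{abelian tensor category} is a non-zero, essentially small, $\QQ$-linear abelian category with a symmetric monoidal structure which is exact in each variable. Again we do not ask for duals. The bounded derived category of such a category $\cA$ is a $2$-ring, and it is Schur-finite if all objects of $\cA$ are. We begin with the abelian form of Deligne's theorem.

\begin{Thm}\label{thm:abelian}
An abelian tensor category $\cA$ admits a faithful exact tensor functor to finite dimensional super vector spaces over some field if and only if its objects are Schur-finite and the tensor product of any two non-zero objects is non-zero.
\end{Thm}

\begin{proof}
The conditions are evidently necessary. Assume that they hold. The image of $f\otimes g$ is the tensor product of the images, so the non-zero morphisms of $\cA$ form a multiplicative set in $\Db(\cA)$. Theorem~\ref{thm:main} gives a fiber functor $\omega$ on $\Db(\cA)$ which is faithful on $\cA$.

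Let $f:X\to X'$ be a monomorphism. Then so is $S_\lambda f$, and therefore
\[
S_\lambda(\operatorname{im}\omega(f))=0\iff S_\lambda f=0\iff S_\lambda X=0\iff S_\lambda\omega(X)=0.
\]
By Remark~\ref{rem:schur}(b), $\operatorname{im}\omega(f)$ and $\omega(X)$ have the same dimension. Thus $\omega(f)$ is injective. Being homological, $\omega$ is then exact on $\cA$.
\end{proof}

A \emph{prime Serre ideal} of $\cA$ is a proper Serre subcategory $\cS$ such that $X\otimes X'\in\cS$ if and only if $X\in\cS$ or $X'\in\cS$.

\begin{Prop}\label{prop:even}
Let $\cA$ be an abelian tensor category in which each object is killed by some exterior power. The primes of $\Db(\cA)$ are exactly the categories $\Db_\cS(\cA)$ of complexes with cohomology in a prime Serre ideal $\cS$.
\end{Prop}

\begin{proof}
These categories are prime by the K\"unneth formula. Conversely, let $\cP$ be a prime. By Corollary~\ref{cor:main} it is the kernel of a fiber functor $\omega$. For $X\in\cA$, the space $\omega(X)$ is purely even and $\omega(X[1])$ is purely odd. So $\omega$ annihilates the connecting morphism of each short exact sequence, and is exact on $\cA$. Hence $\cS=\cP\cap\cA$ is a prime Serre ideal.

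Let $X$ be a bounded complex which vanishes in degrees above $b$. The composite $X^b[-b]\to X\to H^b(X)[-b]$ becomes surjective under $\omega$. We obtain an exact sequence
\[
0\to\omega(\tau^{<b}X)\to\omega(X)\to\omega(H^b(X)[-b])\to0.
\]
By induction on the length of $X$, it lies in $\cP$ if and only if all its cohomology objects do.
\end{proof}

\begin{Rem}[Tannakian categories]
Let $\cA$ be Tannakian of characteristic zero. For $X\neq0$ the unit is a subobject of $X\otimes X^\vee$, so $0$ is the only prime Serre ideal. In a rigid category every thick tensor ideal is an intersection of primes. Proposition~\ref{prop:even} thus recovers the simplicity of $\Db(\cA)$, which is proved in \cite{Gal} by means of algebraic stacks.
\end{Rem}

Now let $M$ be an affine monoid scheme over a field $K$ of characteristic zero, not necessarily of finite type, and let $\rep M$ be its category of finite dimensional representations. For a field extension $\Omega/K$, the points $M(\Omega)$ are the monoidal natural endomorphisms of the functor $V\mapsto V\otimes_K\Omega$. An idempotent $e\in M(\Omega)$ defines the fiber functor $X\mapsto e\cdot(H^*(X)\otimes_K\Omega)$ on $\Db(\rep M)$. We denote its kernel by $\cP_e$.

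\begin{Thm}\label{thm:monoid}
Every prime of $\Db(\rep M)$ is of the form $\cP_e$. We have $\cP_e=\cP_{e'}$ if and only if $e$ and $e'$ have the same rank on every representation.
\end{Thm}

\begin{proof}
The second assertion follows from Corollary~\ref{cor:main}(b). For the first, by Proposition~\ref{prop:even}, it is enough to realize a given prime Serre ideal $\cS$. The matrix coefficients of the objects of $\cS$ form an ideal $I$ of $\mathcal{O}(M)$. The characters $\chi_V$ of the objects $V\notin\cS$ form a multiplicative subset $\Sigma$.

We claim that $I\cap\Sigma=\emptyset$. Suppose that $\chi_V$ is a matrix coefficient of $W\in\cS$. Let $B$ be the finite dimensional algebra dual to the coalgebra of coefficients of $V\oplus W$, and let $J\subset B$ be the annihilator of $W$. All elements of $J$ have trace zero on $V$. As the characteristic is zero, the ideal $J$ acts nilpotently on $V$, and therefore kills its composition factors. These are then simple modules over $B/J$. Since $B/J$ acts faithfully on $W$, they are composition factors of $W$. So $V\in\cS$, as claimed.

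There is thus a field-valued point $m$ of $M$ at which $I$ vanishes and no element of $\Sigma$ does. It acts as zero on the objects of $\cS$, and is not nilpotent on any other representation. On each representation, let $e$ be the projector of the Fitting decomposition onto the part where $m$ is invertible. These projectors are natural and compatible with tensor products. They define an idempotent point $e$ of $M$ which kills exactly the objects of $\cS$.
\end{proof}

\begin{Rem}[Effective Nori motives]
For $\FF\subset\CC$, singular cohomology identifies Nori's effective motives with the representations of an affine monoid scheme over $\QQ$ \cite[Chapter~9]{HMS}. By Theorem~\ref{thm:monoid}, every prime of their derived category is cut out by a projector on the cohomology of pairs, with coefficients in some field, which is natural and compatible with connecting maps and products. One example is the projector onto $\bigoplus_qI^{0,q}$ in Deligne's splitting of the mixed Hodge structure.
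\end{Rem}

\section{Classification of effective motives}

Let $\FF$ be a perfect field and $\ell$ a prime invertible in $\FF$. We abbreviate the two $2$-rings in \eqref{eq:incl} to $\DMe\subset\DM$. The $\ell$-adic homology of the geometric fiber is a fiber functor on both.

\begin{Prop}\label{prop:motives}
Every prime of $\DMe$ which contains the motives with vanishing $\ell$-adic homology is the kernel of a fiber functor. If $\DM$ is simple, then it is Schur-finite, and the conclusion holds for all primes of $\DMe$.
\end{Prop}

\begin{proof}
For every motive $X$, some $S_\lambda X$ has vanishing $\ell$-adic homology. If $\DM$ is simple this forces $S_\lambda X=0$. Now apply Corollary~\ref{cor:main}(a).
\end{proof}

\begin{Rem}[Zero-cycles]
Let $\FF$ be algebraically closed, and let $V,W$ be connected smooth projective varieties with Schur-finite motives, for instance varieties dominated by products of curves \cite{Kim}. In the category of birational motives, which is the idempotent completion of $\DMe/\DMe(1)$, the morphisms from $V$ to $W$ are the classes $z\in\CH_0(W_{\FF(V)})_\QQ$ \cite{KS}. Apply Corollary~\ref{cor:main}(d) to the $2$-ring generated by $V$ and $W$ in that category. We find that all external powers $z^{\times n}\in\CH_0(W^n_{\FF(V^n)})_\QQ$ are non-zero if and only if some fiber functor on this $2$-ring does not annihilate $z$. The method of Mumford and Roitman detects zero-cycles with one such functor, that of regular differential forms. With all of them allowed, it is complete up to nilpotence.
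\end{Rem}

We write $\Nume\subset\Num$ for the categories of effective and of all numerical motives with rational coefficients. They are semisimple abelian, with objects of finite length \cite{Jan}. The primes of $\Kb(\Nume)$ therefore correspond to the prime Serre ideals of $\Nume$.

Both $\DMe$ and $\DM$ carry bounded weight structures, whose hearts are the categories of effective and of all Chow motives \cite{Bon10,Bon11}. We index weights so that $N[a]$ has weight $a$ if $N$ is a Chow motive. The weight complex functor is symmetric monoidal \cite{Aok}. Composing it with the passage to numerical equivalence gives a tensor triangulated functor
\[
\nu:\DM\to\Kb(\Num),
\]
which restricts to $\nu^{\mathrm{eff}}:\DMe\to\Kb(\Nume)$.

\begin{Thm}\label{thm:motives}
The following are equivalent.
\begin{enumerate}
\item $\DM$ is simple.
\item $\Spc(\nu^{\mathrm{eff}}):\Spc(\Kb(\Nume))\to\Spc(\DMe)$ is a homeomorphism.
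\item $\Spc(\nu^{\mathrm{eff}})$ is surjective.
\end{enumerate}
\end{Thm}

The proof uses the following consequences of simplicity. Part (c) is a variant of the minimal weight filtrations of Wildeshaus \cite{Wil}.

\begin{Lem}\label{lem:simple}
Assume that $\DM$ is simple.
\begin{enumerate}
\item Every morphism $f$ with $\nu(f)=0$ is $\otimes$-nilpotent.
\item The functor from effective Chow motives to $\Nume$ is full, conservative and essentially surjective.
\item Every $X\in\DMe$ with weights in $[a,b]$, where $a<b$, is the cone of a morphism $\delta:X'\to N[a]$ in $\DMe$ such that $N$ is a Chow motive, $X'$ has weights in $[a,b-1]$, and $\nu(\delta)=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
The category $\DM$ is Schur-finite by Proposition~\ref{prop:motives}. So is $\Kb(\Num)$, which is generated by the image of $\nu$. By Theorem~\ref{thm:main}, the latter has a fiber functor $\omega$. All fiber functors on $\DM$ have kernel $0$, so by Corollary~\ref{cor:main}(b) they annihilate the same morphisms as $\omega\circ\nu$. Now (a) follows from Corollary~\ref{cor:main}(d).

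A $\otimes$-nilpotent endomorphism of a Chow motive is nilpotent for composition \cite{Voe95}. By (a), the numerically trivial endomorphisms thus form a nil ideal. Idempotents and invertibility lift along nil ideals, which gives (b).

A weight decomposition of $X$ provides a morphism $\delta$ with all the properties in (c) except possibly the last. Choose one for which the length of $\nu(N)$ is minimal, and suppose that $\nu(\delta)\neq0$. Let $N_1[a]\to X'$ be the piece of weight $a$ in a weight decomposition of $X'$. It induces an epimorphism onto the homology of $\nu(X')$ in degree $a$. As $\Nume$ is semisimple, the composite $N_1\to N$ is then numerically non-zero.

By semisimplicity and (b), there are a non-zero effective Chow motive $N'$ and morphisms $N'\to N_1$ and $N\to N'$ such that $N'\to N_1\to N\to N'$ is invertible. It follows that $\delta$ is isomorphic to the direct sum of $\id_{N'[a]}$ and a morphism $\delta'$. The latter has cone $X$ and satisfies the same conditions on weights. This contradicts minimality.
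\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:motives}]
Assume (a), and let $\cP$ be a prime of $\DMe$. By Proposition~\ref{prop:motives} it is the kernel of a fiber functor $\omega$. By Lemma~\ref{lem:simple}(b), the Chow motives in $\cP$ are the preimage of a prime Serre ideal $\cS\subset\Nume$. We claim that
\[
X\in\cP\quad\Longleftrightarrow\quad\text{the homology of }\nu(X)\text{ lies in }\cS.
\]
This holds for shifts of Chow motives, and we argue by induction on the range of weights. Write $X=\cone(\delta)$ as in Lemma~\ref{lem:simple}(c). The morphism $\delta$ is $\otimes$-nilpotent in $\DM$, hence in the full subcategory $\DMe$, and so $\omega(\delta)=0$. Thus both $\omega$ and $\nu$ take the same value on $X$ as on $N[a]\oplus X'[1]$. The claim follows.

This proves that $\Spc(\nu^{\mathrm{eff}})$ is surjective. Every object of $\Kb(\Nume)$ is a sum of shifts of numerical motives, so $\nu^{\mathrm{eff}}$ is essentially surjective. Hence $\Spc(\nu^{\mathrm{eff}})$ is injective, and every basic closed subset of its source is the preimage of a closed subset. This gives (b), which implies (c).

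Assume (c), and let $\cQ$ be a prime of $\DM$. Then $\cQ\cap\DMe$ comes from a prime Serre ideal $\cS\subset\Nume$ which does not contain the Lefschetz motive $\mathbb{L}=\QQ(1)[2]$. Let $N\in\Nume$ be non-zero. For large $d$ the motive $N^\vee\otimes\mathbb{L}^{\otimes d}$ is effective, and its tensor product with $N$ has $\mathbb{L}^{\otimes d}$ as a summand. So $N\notin\cS$, and $\cS=0$. Since every motive has an effective twist, $\cQ$ is the kernel of $\nu$. The rigid category $\DM$ thus has a single prime, and is simple.
\end{proof}

\section{Description by slopes and Hodge numbers}

It remains to describe the prime Serre ideals of $\Nume$. One combinatorial argument covers both $\Fp$ and $\CC$.

Let $Y$ be a profinite set, and let $\Lambda$ be an abelian group with a homomorphism to the locally constant functions $Y\to\QQ$. Let $C\subset\Lambda$ be the submonoid of elements which are non-negative on $Y$. Let $\cN$ be a semisimple abelian tensor category with objects of finite length. Suppose that each $N\in\cN$ has a finite multiset of \emph{exponents} in $C$, and write $\ch(N)\in\QQ[C]$ for their formal sum. We impose the following conditions.
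\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $\ch$ is additive and multiplicative, and $\ch(\unit)=1$.
\item The elements $\ch(N)$, for $N$ running through the simple objects up to isomorphism, are linearly independent.
\item Every element of $C$ is an exponent of some object.
\item The $i$th elementary symmetric function of the exponents of $N$, computed in $\QQ[C]$, is $\ch$ of a summand of $N^{\otimes i}$.
\end{enumerate}

\begin{Lem}\label{lem:faces}
The prime Serre ideals of $\cN$ are exactly the subcategories
\[
\cS_Z=\{N\mid\text{no exponent of }N\text{ vanishes identically on }Z\},
\]
where $Z$ runs through the closed subsets of $Y$.
\end{Lem}

\begin{proof}
A sum of two elements of $C$ vanishes on $Z$ if and only if both do. So $\cS_Z$ is prime.

Conversely, let $\cS$ be a prime Serre ideal. Let $B\subset\QQ[C]$ be the subring spanned by all $\ch(N)$, and $I\subset B$ the ideal spanned by those with $N\in\cS$. By (E2), $I$ is disjoint from the multiplicative set $\Sigma=\{\ch(N)\mid N\notin\cS\}$. By (E3) and (E4), $\QQ[C]$ is integral over $B$. Lying over provides a homomorphism $m$ from $\QQ[C]$ to a field which annihilates $I$ and no element of $\Sigma$. Put $F=\{c\in C\mid m(c)\neq0\}$.

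If $N\notin\cS$ then $m(\ch N)\neq0$, so $N$ has an exponent in $F$. If $N\in\cS$, then by (E4), $m$ annihilates all elementary symmetric functions of its exponents, so $N$ has no exponent in $F$.

Let $Z\subset Y$ be the set of common zeros of $F$. It remains to see that any $c\in C$ which vanishes on $Z$ lies in $F$. The set $F$ is closed under sums, and zero sets are open and closed. By compactness, $c$ vanishes on the zero set of a single $f\in F$. Then $nf-c\in C$ for large $n$, and $m(c)\,m(nf-c)=m(f)^n\neq0$.
\end{proof}

We first apply this over $\Fp$. Let $Y$ be the set of $p$-adic places of $\QQ^{\mathrm{cm}}$, with its action of $\Gamma=\operatorname{Gal}(\QQ^{\mathrm{cm}}/\QQ)$. An eigenvalue $\pi$ of the $q$-Frobenius on the $\ell$-adic cohomology of a motive has a \emph{slope function} $y\mapsto v_y(\pi)/v_y(q)$ on $Y$. The collection of these functions does not depend on the model over a finite field. Let $\DMab\subset\DMe(\Fp;\QQ)$ be the thick subcategory generated by the motives of abelian varieties. For a closed subset $Z\subset Y$, put
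\[
\cP_Z=\{X\mid\text{no slope function of }X\text{ vanishes identically on }Z\}.
\]

\begin{Thm}\label{thm:finite}
The assignment $Z\mapsto\cP_Z$ induces a bijection
\[
\{Z\subset Y\text{ closed}\mid Z\cap\iota Z=\emptyset\text{ or }Z=Y\}/\Gamma\xrightarrow{\ \sim\ }\Spc(\DMab).
\]
For such subsets, $\cP_Z\subset\cP_{Z'}$ if and only if $gZ\subset Z'$ for some $g\in\Gamma$. If $\DM(\Fp;\QQ)$ is simple and the Tate conjecture holds over finite fields of characteristic $p$, the same description applies to $\Spc(\DMe(\Fp;\QQ))$.
\end{Thm}

\begin{proof}
The Tate conjecture holds for abelian varieties over finite fields by \cite{OAI,Mil99}. By Kahn's theorem \cite{Kah}, rational and numerical equivalence then agree on these varieties with $\QQ$-coefficients, and their higher $K$-groups are torsion. So $\nu$ identifies $\DMab$ with $\Kb(\cN)$, where $\cN\subset\Nume$ is generated by abelian varieties under sums and summands.

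Let $\Lambda$ be the group of locally constant functions $f:Y\to\QQ$ for which $f+f\circ\iota$ is a constant integer $w(f)$. It is the group of slope functions of Weil numbers. By the Tate conjecture, a simple object of $\cN$ is determined by its slope functions, which form one $\Gamma$-orbit; see \cite[\S\,2]{Mil94} for both facts. Slope functions of effective motives are non-negative, and we take them as exponents. Then (E1) and (E2) hold. For (E4), take exterior powers after changing the commutativity constraint by the usual signs.

For (E3) we argue as in \cite{MR}. Let $f\in C$ be non-zero, so that $w=w(f)\geq1$. The function $f/w$ lies in $C$ and has weight one. By Honda's theorem it occurs in $H^1(A)$ for an abelian variety $A$. Then $f$ occurs in $H^w(A^w)$.

By Lemma~\ref{lem:faces}, the primes are the $\cP_Z$. If $Z$ meets $\iota Z$, an element of $C$ vanishing on $Z$ has weight zero and is itself zero. In that case $\cP_Z=\cP_Y$. If $Z\cap\iota Z=\emptyset$, then $Z$ is an intersection of open and closed sets $U$ with $U\cap\iota U=\emptyset$. The function equal to $0$ on $U$, to $1$ on $\iota U$ and to $1/2$ elsewhere belongs to $C$. So each $Z$ in the statement is the set of common zeros of $F_Z=\{f\in C\mid f|_Z=0\}$.

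If $gZ\subset Z'$ then $\cP_Z=\cP_{gZ}\subset\cP_{Z'}$. Conversely, suppose that $\cP_Z\subset\cP_{Z'}$, and let $f\in F_{Z'}$. The simple motive with slope function $f$ is not in $\cP_{Z'}$, hence not in $\cP_Z$. Thus the closed set $\{g\in\Gamma\mid f|_{gZ}=0\}$ is non-empty. These sets are stable under finite intersections, since $F_{Z'}$ is closed under sums. An element $g$ of their intersection satisfies $gZ\subset Z'$. Finally, $hZ\subset Z$ implies $hZ=Z$ for $h\in\Gamma$, as one sees in the finite $\Gamma$-equivariant quotients of $Y$. So $\cP_Z=\cP_{Z'}$ only if $Z$ and $Z'$ are conjugate.

Under the assumptions of the last sentence, homological and numerical equivalence agree by Lemma~\ref{lem:simple}(a). Every simple numerical motive is then determined by its slope functions \cite[\S\,2]{Mil94}. By (E3) we get $\cN=\Nume$, and we conclude with Theorem~\ref{thm:motives}.
\end{proof}

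\begin{Rem}[The shape of the spectrum]
The support of the simple motive with slope function $f$ consists of the classes of those $Z$ on which a conjugate of $f$ vanishes. These supports generate the closed subsets, which determines the topology. The closed point $\cP_\emptyset=0$ is the only prime which does not contain $\QQ(1)$. Singletons $Z$ are all conjugate, and give the ideal of motives whose crystalline cohomology has no part of slope zero. The generic point $\cP_Y$ consists of the motives without cohomology of weight zero. Since $Y$ is infinite and $\iota$ acts freely on it, there are chains of primes of any length.
\end{Rem}

We turn to $\FF=\CC$, and assume the generalized Hodge conjecture in Grothendieck's form \cite{Gro}. Up to the signs in the commutativity constraint, cohomology then identifies $\Num^{\mathrm{op}}$ with a Tannakian subcategory of the polarizable Hodge structures. The effective motives correspond to those objects whose types $(p,q)$ all satisfy $p,q\geq0$.

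Let $G$ be the Tannakian group, which is connected and pro-reductive. Let $\mu$ be the cocharacter acting on $H^{p,q}$ with exponent $p$. Choose a maximal torus $T\subset G_\CC$ containing its image, and let $\Lambda$ be the character group of $T$. Call a cocharacter $y\in\Hom(\Lambda,\ZZ)$ a \emph{Hodge grading} if on every motive it has the same exponents as $\mu$, counted with multiplicities. Each element of $\Lambda$ takes finitely many values on the set $Y$ of Hodge gradings, and $Y$ is a closed subset of a product of finite sets. So $Y$ is profinite.

\begin{Thm}\label{thm:hodge}
Assume that $\DM(\CC;\QQ)$ is simple and that the generalized Hodge conjecture holds. The primes of $\DMe(\CC;\QQ)$ are the ideals
\[
\{X\mid\text{no non-zero vector of }\operatorname{gr}^WH^*(X;\CC)\text{ is fixed by all }y\in Z\},
\]
where $Z$ runs through the closed sets of Hodge gradings.
\end{Thm}

\begin{proof}
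The weight spectral sequence identifies $\operatorname{gr}^WH^*(X;\CC)$ with the realization of the homology of $\nu(X)$. By Theorem~\ref{thm:motives} and Lemma~\ref{lem:faces}, it is therefore enough to check (E1)--(E4) for $\Nume$, with the $T$-weights as exponents. These weights lie in $C$ by the definition of $Y$. Conditions (E1) and (E4) are clear, and (E2) holds because $G$ is connected.

For (E3), let $c\in C$, and let $N$ be the irreducible rational representation of $G$ which has $c$ as an extremal weight. The Weyl group acts on $\Lambda$, and so does $\operatorname{Gal}(\overline\QQ/\QQ)$, through the based root datum. Let $\Delta$ be the group they generate. It preserves the multiset of weights of each rational representation, so $\Delta\mu\subset Y$. Thus $\mu$ is non-negative on $\Delta c$. The weights of $N$ lie in the convex hull of $\Delta c$. Hence $p\geq0$ for all Hodge types of $N$, and $q\geq0$ by Hodge symmetry. So $N$ is effective.
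\end{proof}

For $Z=\{\mu\}$ this prime consists of the motives without classes of type $(0,q)$. For $Z=Y$ it consists of the motives without cohomology of weight zero.

\end{document}
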